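\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cl}{\mathcal L}
\newcommand{\cg}{\mathcal G}
\newcommand{\ct}{\mathcal T}
\newcommand{\cz}{\mathcal Z}
\newcommand{\ch}{\mathcal H}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\p}{\partial}
\newcommand{\wq}{\widetilde Q}
\newcommand{\n}[2]{\|#1\|_{#2}}

\begin{document}

\title[The Zakharov system with rough sound waves]{The Zakharov system with rough sound waves: global well-posedness below $H^{-1/2}$ and the sharp threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Zakharov system on the line, with the Schr\"odinger component in $H^k$ and the sound wave in $H^l$. The existing theory stops at $l=-\frac12$, below which the solution map is not $C^2$. We prove that the system is nevertheless globally well-posed when $l\le-\frac12$ and $-\frac12-l<k<\min\{5(l+1),l+2\}$. This range reaches every $l>-\frac{11}{12}$. The proof keeps the rough free wave in the linear operator, and uses a normal form to remove the part of the solution that this wave forces.

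We then construct explicit Schr\"odinger waves that are trapped by a sound wave, and use them to prove norm inflation. For $\frac5{12}<k<\frac32$, the threshold for well-posedness is exactly $l=\max\{\frac k5-1,k-2\}$. In particular, it is $l=-\frac45$ when $k=1$.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the Zakharov system on the real line,
\begin{equation}\label{Z}
\left\{\begin{array}{l}
iu_t+u_{xx}=nu,\\
n_t+m_x=0,\qquad m_t+n_x=-(|u|^2)_x,\\
(u,n,m)|_{t=0}=(u_0,n_0,m_0)\in\ch^{k,l}:=H^k\times H^l\times H^l .
\end{array}\right.
\end{equation}
It was introduced in \cite{Zak} to describe Langmuir waves in a plasma. The complex function $u$ is the envelope of the electric field, and the real functions $n,m$ are the density fluctuation and the velocity of the ions. Only $u$ disperses: the sound waves $n_\pm=\frac12(n\pm m)$ are transported with velocities $\pm1$. We ask how rough the sound waves can be before \eqref{Z} ceases to define a continuous flow.

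\subsection{Well-posedness of the Zakharov system}
Data in $H^\infty=\bigcap_r H^r$ have unique global solutions with values in $H^\infty$, see \cite{SS,GTV}. We call these \emph{smooth solutions}. They conserve the mass and the energy,
$$
\int|u|^2dx,\qquad \int\Big(|u_x|^2+n|u|^2+\frac{n^2+m^2}2\Big)dx .
$$
Following Bourgain and Colliander \cite{BC}, Ginibre, Tsutsumi and Velo \cite{GTV} proved local well-posedness for $-\frac12<k-l\le1$ and $2k\ge l+\frac12\ge0$. Colliander, Holmer and Tzirakis \cite{CHT} showed that solutions are global at the corner $(k,l)=(0,-\frac12)$. Sanwal \cite{San} widened the range of $k-l$, for $l>-\frac12$. For recent work on the periodic problem, see \cite{Wang} and its references.

On the negative side, Holmer \cite{Hol} proved that the solution map is not $C^2$ when $l<-\frac12$, and that it is not uniformly continuous when $k=0$ and $l<-\frac32$. Further ill-posedness results are in \cite{BL,Gru}. Thus $l=-\frac12$ is the limit of Picard iteration. This leaves open whether it is also the limit of well-posedness, and to our knowledge no well-posedness result was known for any $l<-\frac12$. Our first theorem answers this question. Put
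$$
\ka(\si)=\min\{5\si,\,1+\si\}.
$$

\begin{theorem}[Global well-posedness]\label{th:wp}
Let $l\le-\frac12$ and $-\frac12-l<k<\ka(l+1)$. For every $T>0$, the map that sends smooth data to smooth solutions has a unique continuous extension
$$
\ch^{k,l}\to C([-T,T];\ch^{k,l}).
$$
The resulting functions solve \eqref{Z} in the sense of distributions. Here $nu$ is the distributional limit of $(P_{\le M}n)u$ as $M\to\infty$, where $P_{\le M}$ is a smooth cutoff to frequencies $|\xi|\lesssim M$.
\end{theorem}

This is the notion of well-posedness used for KdV in \cite{KV}. The range of $k$ is nonempty exactly when $l>-\frac{11}{12}$. The lower bound on $k$ is needed only to compare two solutions. Bounds for a single solution hold down to $l>-1$.

\begin{theorem}[Global bounds and smoothing]\label{th:ap}
Let $-1<l\le-\frac12$, $0<k<\ka(l+1)$ and $0\le r<\min\{k,1\}$. Every smooth solution satisfies
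$$
\sup_{|t|\le T}\Big(\n{u(t)}{H^k}+\sum_\pm\n{n_\pm(t)-n_\pm(0,\cdot\mp t)}{H^{l+r}}\Big)\le C\big(T,\n{(u_0,n_0,m_0)}{\ch^{k,l}}\big).
$$
\end{theorem}

Our starting point is the method of Christov, Hakkaev, Oh and Stefanov \cite{CHOS} for the Drinfeld--Sokolov--Wilson system, which also couples a dispersive equation to a dispersionless one. They write the dispersionless component as its rough initial value plus a smoother correction. They then use a normal form, in the sense of \cite{Sha}, to filter out the part of the dispersive component that the rough term forces. In the same way, we write $n=V+z$ with $V$ a free wave, and we treat the forced part of $u$ by a normal form.

In \cite{CHOS}, the quadratic interaction with the rough term is non-resonant. Here it is not: $V$ reflects frequency $N$ to frequency about $-N$, in a time that can be as short as $N^{2l+1}\ll1$. We do not treat this reflection as a perturbation. It is caused by a real potential that almost commutes with a cutoff in the \emph{time} frequency, so it drops out of the $L^2$ estimate for each such piece of $u$. Its only cost is a weaker local smoothing estimate.

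Several other tools have earlier sources. Normal forms were used for the Zakharov system by Guo and Nakanishi \cite{GN}. Candy, Herr and Nakanishi \cite{CHN} include the free wave in the linear operator, and use weights in the time frequency, in dimensions $d\ge4$. The local smoothing norm is that of \cite{KPV}. Combining an energy estimate with modulation bounds read off from the equation follows Molinet and Vento \cite{MV}. The passage to long times uses the iteration of \cite{CHT}.

\subsection{Trapped waves}
The loss of local smoothing is real, because a sound wave can trap a Schr\"odinger wave of high frequency. The example is a moving von Neumann--Wigner potential \cite{NW}.

\begin{proposition}\label{prop:trap}
Let $N,\ell\ge1$ and $h(y)=4y/(\ell^2+y^2)$. Define
\begin{align*}
W(y)&=-2Nh\sin 2Ny-h'\sin^2Ny+h^2\sin^4Ny,\\
\psi(y)&=\ell^{-\frac12}g(y)\sin Ny,\qquad g(y)=\exp\Big(-\int_0^yh(y')\sin^2Ny'\,dy'\Big).
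\end{align*}
Then $\Psi(t,x)=e^{i(\frac x2-\frac t4-N^2t)}\psi(x-t)$ solves $i\Psi_t+\Psi_{xx}=W(x-t)\Psi$. Moreover,
$$
g(y)=\frac{1+O(N^{-1})}{1+y^2/\ell^2},\qquad \n{W}{H^l}\lesssim N^{l+1}\ell^{-\frac12}\quad(-1\le l\le0).
$$
\end{proposition}

A free Schr\"odinger wave of frequency $N$ travels a distance $2N$ in unit time. When $l<-\frac12$, a potential that is small in $H^l$ can confine it to a length $\ell\ll N$.

\subsection{On the sharpness of the range}
The condition $k<\ka(l+1)$ is equivalent to
$$
l>l_*(k):=\max\Big\{\frac k5-1,\;k-2\Big\}.
$$
The restriction by $k-2$ is familiar, cf.\ \cite{CHN,Gru}. The other one comes from a different mechanism. Two colliding sound waves of frequency about $N^2$ can transfer mass from low frequencies to the trapped wave $\Psi$.

\begin{theorem}[Norm inflation]\label{th:ni}
Let $\frac5{12}<k<\frac32$, $l<l_*(k)$ and $T>0$. There is a sequence of smooth solutions whose data tend to $0$ in $\ch^{k,l}$, while $\sup_{0\le t\le T}\n{u(t)}{H^k}\to\infty$.
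\end{theorem}

For $\frac5{12}<k<\frac32$, Theorem \ref{th:wp} covers all of $l_*(k)<l\le-\frac12$, so $l_*(k)$ is the exact threshold. We do not decide the endpoint $l=l_*(k)$. For $0<k\le\frac5{12}$, we do not know whether the condition $l>-\frac12-k$ is necessary.

Section \ref{sec:2} constructs the trapped waves and the sound waves that drive them. Section \ref{sec:3} proves Theorems \ref{th:ap} and \ref{th:wp}, in that order. Section \ref{sec:4} compares small solutions with solutions of a linear equation, and Section \ref{sec:5} deduces Theorem \ref{th:ni}. The local smoothing lemma is proved in the Appendix.

\section{Construction of the trapped waves}\label{sec:2}
Throughout, $\cl=i\p_t+\p_x^2$. We fix an even smooth function $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

\begin{proof}[Proof of Proposition \ref{prop:trap}]
Since $g'=-gh\sin^2Ny$, differentiation gives $-\psi''+W\psi=N^2\psi$. The equation for $\Psi$ follows by a Galilean transformation. Integration by parts shows that $\int_0^yh\cos2Ny'\,dy'=O((N\ell)^{-1})$, which gives the formula for $g$. Finally,
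$$
\n{he^{\pm2iNy}}{H^l}\lesssim N^l\n{h}{H^1}\lesssim N^l\ell^{-\frac12},
$$
and the last two terms of $W$ are $O(\ell^{-3/2})$ in $L^2$.
\end{proof}

We now add the two colliding waves, and correct $\Psi$ accordingly.

\begin{lemma}\label{le:drive}
Let $0<\rho<\frac14$. For large $N$, there are real $a_\pm\in H^\infty$ and $\Phi\in C^1([0,1];H^\infty)$ with the following properties as $N\to\infty$. Here $V=a_+(x-t)+a_-(x+t)$.
\begin{enumerate}
\item $\n{a_\pm}{H^{\si-1}}\to0$ for $0<\si<\rho$.
\item $\n{\Phi(t)}{H^{-s}}\lesssim N^{-s}$ for $0\le s\le1+2\rho$.
\item $N^{5\rho}(\cl-V)\Phi\to-i\chi(x-t)\chi(x+t)$ weakly in $L^2([0,1]\times\R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\ell=N^{2\rho}$ in Proposition \ref{prop:trap}. Put
$$
\omega=N+\tfrac12,\qquad \phi_\pm=\tfrac12(\omega^2\pm\omega)(x\mp t),\qquad b=N^{2-2\rho}\sum_\pm\chi(x\mp t)\cos\phi_\pm ,
$$
and $V=W(x-t)+b$. The profiles of $V$ are $O(N^{\si-\rho})$ in $H^{\si-1}$, which proves (1).

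The product $b\Psi$ is a sum of four terms $e^{i(px+qt)}F$ with $|p|=|q|=\frac12N^2+O(N)$. Each $F$ is supported in $|x|\le3$ and satisfies $|\p_t^\alpha\p_x^\beta F|\lesssim N^{2-3\rho}N^{2\alpha+\beta}$. We have
$$
\cl(e^{i(px+qt)}F)=-p^2e^{i(px+qt)}(1-R)F,\qquad R=p^{-2}(2ip\p_x-q+\cl),
$$
and each application of $R$ improves the bounds on $F$ by $N^{-1}$. Let $\Theta$ be the sum of the four functions $-p^{-2}e^{i(px+qt)}(1+R+\dots+R^4)F$. Then
$$
\cl\Theta=b\Psi+O(N^{-3}),\qquad \Theta=-4N^{-4}b\Psi+O(N^{-3-3\rho})=O(N^{-2-3\rho}),
$$
uniformly, and all terms are supported in $|x|\le3$. Set $\Phi=\Psi+\Theta$.

To prove (2), use $\psi=N^{-2}(-\psi''+W\psi)$, together with $\n{\psi}{H^{2-s}}\lesssim N^{2-s}$ and $\n{W}{L^\infty}\lesssim N^{1-2\rho}$.

For (3), the same bound on $W$ gives
$$
(\cl-V)\Phi=-V\Theta+O(N^{-3})=4N^{-4}b^2\Psi+O(N^{-1-5\rho}).
$$
Let $\omega'=\frac12-N$. Up to an error that tends to zero uniformly, $4N^{5\rho-4}b^2\Psi$ equals
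$$
\frac2i\Big(\sum_\pm\chi(x\mp t)\cos\phi_\pm\Big)^2\Big(e^{i(\omega x-\omega^2t)}-e^{i(\omega'x-\omega'^2t)}\Big).
$$
Expand this into exponentials. Since $\phi_+-\phi_-=\omega x-\omega^2t$, one term equals $-i\chi(x-t)\chi(x+t)$. In every other term the space-time frequency tends to infinity, so these terms converge weakly to zero.
\end{proof}

\section{Well-posedness of the Zakharov system}\label{sec:3}
The estimates of this section depend on three parameters, which we always assume to satisfy
\begin{equation}\label{par}
0<\si<\tfrac12,\qquad 0\le j\le1,\qquad 0\le s<\ka(\si),\qquad s\le j+\si .
\end{equation}
The free wave has regularity $\si-1$, its correction is $j$ derivatives smoother, and the Schr\"odinger wave has regularity $s$. Averaging the two terms in $\ka$ shows that $s<\frac12+3\si$. We also fix a sound speed $c\in(0,1]$. All constants are independent of $c$.

\subsection{Preliminaries}
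In this section $K,M,N\ge1$ are dyadic numbers, and $C_0$ is a large fixed dyadic constant. The notation $A\ll B$ means that $B/A$ exceeds a sufficiently large constant. We write $\n{\cdot}{2}$ for the norm of $L^2_{t,x}(\R^2)$, and put $\n{f}{*}=\n{f}{2}+\n{f}{L^\infty_tL^2_x}$.

Let $P_{\le M}$, $Q_{\le N}$ and $\Pi_N$ be the Fourier multipliers $\chi(\xi/M)$, $\chi(\tau/N^2)$ and $\mathbf 1_{|\xi|\le4N}$. Set
$$
P_M=P_{\le M}-P_{\le M/2},\qquad Q_N=Q_{\le N}-Q_{\le N/2},
$$
$$
\wq_N=Q_{\le2N}-Q_{\le N/4},\qquad \Delta_K=\Pi_{2K}-\Pi_K ,
$$
where operators with index less than $1$ are zero. For $N\ge2$, the symbol of $Q_N$ is supported in $N^2/4\le|\tau|\le2N^2$. The symbol of $\wq_N$ equals $1$ for $N^2/8\le|\tau|\le4N^2$. We write $\n{f}{B^r}=\sup_MM^r\n{P_Mf}{L^2}$ for $r\ne0$, and $B^0=L^2$.

Mixed norms along the sound characteristics are defined by
$$
\n{f}{L^{p,q}_\pm}=\n{f(t,y\pm ct)}{L^p_yL^q_t},\qquad \n{f}{S}=\max_\pm\n{f}{L^{\infty,2}_\pm},\qquad \n{F}{S'}=\sup_{\n{f}{S}\le1}\n{Ff}{L^1_{t,x}} .
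$$
They are translation invariant, so the smooth cutoffs are bounded in them. Note that $\n{f}{S}\le\n{f}{L^2_tL^\infty_x}$ and $\n{F}{L^2_tL^1_x}\le\n{F}{S'}$.

We decompose a function of $(t,x)$ as
$$
v=\sum_Kv_K,\qquad v_K=A_Kv+E_Kv,\qquad A_K=Q_K\Pi_K,\qquad E_K=Q_{\le K}\Delta_K .
$$
The partial sums telescope to $v_{\le K}=Q_{\le K}\Pi_{2K}v$. The blocks $A_K$ cover the parabola $\tau=-\xi^2$. The blocks $E_K$, and also $\wq_N\Delta_K$ for $N\le K$, lie in the elliptic region
\begin{equation}\label{ell}
|\xi|\ge4,\qquad 2|\tau|\le\xi^2 .
\end{equation}
Our solution space is given by
\begin{align*}
\n{v}{X^s}&=\n{v}{*}+\sup_N\big(N^s\n{A_Nv}{*}+N^{s+\si}\n{A_Nv}{S}\big)+\n{v}{Y^s},\\
\n{v}{Y^s}&=\sup_K\big(K^{1+\si}\n{E_Kv}{2}+K^s\n{E_Kv}{L^\infty_tL^2_x}\big)+\sup_NN^{s-\si}\sum_{K\ge N}K^{1-\si}\n{\wq_N\Delta_Kv}{2}.
\end{align*}
These norms increase with $s$. If $\n{v}{X^s}\le1$, then $\n{v}{L^\infty_tB^s}\lesssim1$, and Bernstein's inequality gives
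\begin{gather}
\n{v_K}{*}+\n{v-v_{\le K}}{*}\lesssim K^{-s},\qquad \n{v_K}{S}\lesssim K^{-\si-\min\{s,\frac12\}},\label{X1}\\
\n{v_{\le K}}{L^2_tL^\infty_x}+\n{v_{\le K}}{L^\infty_{t,x}}\lesssim K^\nu\qquad\text{if }\nu>0\text{ and }\nu\ge\tfrac12-s.\label{X2}
\end{gather}
In particular, $v$ and $v_{\le K}$ are bounded in $S$. The next lemma is proved in the Appendix.

\begin{lemma}\label{le:ls}
If $w=A_Nv$ and $\cl w=\Pi_N(F_1+F_2)$, then
$$
\n{w}{S}\lesssim N^{-\si}\n{w}{2}+N^{\si-1}\n{F_1}{2}+N^{-1}\log(2N)\n{F_2}{S'} .
$$
\end{lemma}

\subsection{Reduction to small potentials}
Let $\lambda\ge1$ be dyadic. Replace $u$ and $n_\pm$ by $\lambda^{-3/2}u(t/\lambda^2,x/\lambda)$ and $\lambda^{-2}n_\pm(t/\lambda^2,x/\lambda)$. With $c=1/\lambda$ and $D_\pm=\p_t\pm c\p_x$, the system \eqref{Z} becomes
\begin{equation}\label{Zc}
\cl u=(n_++n_-)u,\qquad D_\pm n_\pm=\mp\tfrac12(|u|^2)_x .
\end{equation}
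The mass is multiplied by $\lambda^{-2}$. The norms $\n{u}{B^j}$ and $\n{n_\pm}{B^{\si-1}}$ are multiplied by $O(\lambda^{-1/2})$, so bounded data can be made small.

By a \emph{potential} we mean a function on $\R^2$ together with a decomposition into real terms,
$$
n=V+z,\qquad V=a_+(x-ct)+a_-(x+ct),\qquad z=z_++z_- .
$$
We always assume, qualitatively, that $a_\pm\in H^\infty$ and that $z_\pm,D_\pm z_\pm\in L^\infty_tH^r_x$ for every $r$. We measure $n$ by
$$
\n{n}{W^j}=\sum_\pm\Big(\n{a_\pm}{B^{\si-1}}+\sup_MM^{j+\si-1}\n{P_Mz_\pm}{L^{2,\infty}_\pm}+\sup_MM^{j-\frac32}\n{P_MD_\pm z_\pm}{L^\infty_tL^2_x}\Big).
$$
Suppose $\n{n}{W^j}\le1$, and write $n_{\le M}=P_{\le M}n$. H\"older's inequality gives
\begin{equation}\label{W1}
\begin{gathered}
\n{n_{\le M}f}{2}\lesssim M^{1-\si}\n{f}{S},\qquad \n{n_{\le M}f}{S'}\lesssim M^{1-\si}\n{f}{2},\\
\n{n_{\le M}}{L^\infty_tL^2_x}\lesssim M^{1-\si}.
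\end{gathered}
\end{equation}
The same bounds hold for $P_Mz$ with an extra factor $M^{-j}$.

The free wave $V$ has Fourier support in $|\tau|\le|\xi|$. The full potential is small at high time frequencies:
\begin{equation}\label{W2}
\n{(1-Q_{\le N})n_{\le M}}{L^\infty_tL^2_x}\lesssim N^{-2}M^{\frac32-j}\qquad\text{if }M\ll N^2 .
\end{equation}
Indeed, $f=(1-Q_{\le N})P_{\le M}z_\pm$ satisfies $N^2\|f\|\lesssim\|\p_tf\|\le\|D_\pm f\|+2M\|f\|$ in $L^\infty_tL^2_x$, and the last term can be absorbed.

\subsection{Normal form transformation}
Let $\cg$ be a smooth bounded Fourier multiplier that equals $-(\tau+\xi^2)^{-1}$ in the region \eqref{ell}, so that it inverts $\cl$ there. The normal form is
$$
\ct(v,n)=\cg(nv).
$$
If $\cl v=nv$, then $v-\ct(v,n)$ has no Fourier support in the interior of \eqref{ell}.

\begin{lemma}\label{le:nf}
We have $\n{\ct(v,n)}{Y^s}\lesssim\n{n}{W^j}\n{v}{X^s}$.
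\end{lemma}

\begin{proof}
Normalize both norms to $1$. On the blocks $E_K$ and $\wq_N\Delta_K$, $N\le K$, the operator $\cg$ acts as convolution with a kernel of $L^1$ norm $O(K^{-2})$. The cutoff $J_K=Q_{\le4K}\Pi_{2K}$ equals $1$ on these blocks. By the spatial supports,
$$
J_K(nv)=J_K\big(n_{\le16C_0K}\,v_{\le C_0K}\big)+\sum_{M>C_0K}J_K\big(n_{\le16M}E_Mv\big)+\sum_{M>C_0K}J_K(nA_Mv).
$$
Call the three terms $I$, $II$ and $III$.

By \eqref{W1}, \eqref{X1}, and \eqref{X2} with $\nu=1+\si-s$,
$$
\n{I}{2}\lesssim K^{1-\si},\qquad \n{I}{L^\infty_tL^2_x}\lesssim K^{2-s}.
$$

The product $n_{\le16M}E_Mv$ is $O(M^{-2\si})$ in $L^2_tL^1_x$ and $O(M^{1-\si-s})$ in $L^\infty_tL^1_x$. Bernstein's inequality in $x$ and $t$ gives $\n{II}{2}\lesssim K^{\frac12-2\si}$ and
$$
\n{II}{L^\infty_tL^2_x}\lesssim\sum_{M\le K^{3/2}}K^{\frac12}M^{1-\frac23s}+\sum_{M>K^{3/2}}K^{\frac32}M^{-2\si}\lesssim K^{2-s}.
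$$
Here we used $s<\frac32$ and $s<\frac12+3\si$.

In $III$, the factor $A_Mv$ has time frequency at least $M^2/4$, which the potential has to cancel. We may therefore replace $n$ by $(1-Q_{\le M/4})n_{\le8M}$. By \eqref{W2} and Bernstein's inequality,
\begin{equation}\label{III}
\n{III}{*}\lesssim\sum_{M>C_0K}K^{\frac12}M^{-\frac12}M^{-s}\lesssim K^{-s}.
\end{equation}
Altogether,
\begin{equation}\label{JK}
\n{J_K(nv)}{2}\lesssim K^{1-\si},\qquad \n{J_K(nv)}{L^\infty_tL^2_x}\lesssim K^{2-s}.
\end{equation}
This bounds the first supremum in $Y^s$. For the second, we need
\begin{equation}\label{sec}
\sum_{K\ge N}K^{-1-\si}\n{\wq_N\Delta_K(nv)}{2}\lesssim N^{\si-s}.
\end{equation}

\textbf{Case 1:} $K\gtrsim N^2$. By \eqref{JK}, these terms sum to $O(N^{-4\si})$. This suffices because $s<5\si$.

\textbf{Case 2:} $N\le K\ll N^2$. The terms $II$ and $III$ contribute $O(N^{-\frac12-3\si}+N^{-s})$ to \eqref{sec}. In $I$, the pieces $v_M$ with $M>N/C_0$ contribute
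$$
\lesssim\sum_{K\ge N}K^{-2\si}N^{-\si-\min\{s,\frac12\}}\lesssim N^{-s},
$$
by \eqref{W1} and \eqref{X1}. There remains $v_{\le N/C_0}$, for which only the frequencies $|\xi|\sim K$ of $n$ matter. That part of $V$ has time frequency $O(K)\ll N^2$, so its product with $v_{\le N/C_0}$ is annihilated by $\wq_N$. The corresponding part of $z$ contributes $\sum_{K\ge N}K^{-2\si-j}\lesssim N^{-s}$. This proves \eqref{sec}.
\end{proof}

\subsection{Remaining multilinear estimates}
On the blocks $A_N$, the product $nv$ consists of one large term, which is harmless in $L^2$ estimates, and of errors.

\begin{lemma}\label{le:core}
For each $N$ we can write $A_N(nv)=\Pi_N\big(n_{\le8N}A_Nv+G_1+G_2\big)$, where
$$
N^s\n{G_1}{2}+N^{s-\si}\n{G_2}{S'}\lesssim\n{n}{W^j}\n{v}{X^s}.
$$
\end{lemma}

\begin{proof}
Normalize both norms to $1$. For bounded $N$, the claim follows from \eqref{JK} and \eqref{W1}. For large $N$, split
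\begin{align*}
v={}&\wq_N\Pi_Nv+\sum_{K\ge N}\wq_N\Delta_Kv+(1-\wq_N)v_{\le C_0N}\\
&+\sum_{M>C_0N}(1-\wq_N)E_Mv+\sum_{M>C_0N}A_Mv .
\end{align*}

\textbf{First term.} Let $f=\wq_N\Pi_Nv$, so that $\n{f}{2}\lesssim N^{-s}$. With $a=n_{\le8N}$,
$$
A_N(nf)=\Pi_N\big(aA_Nv+[Q_N,a]f\big).
$$
The kernel of $Q_N$ has first absolute moment $O(N^{-2})$. Hence the commutator is a superposition, of total mass $O(N^{-2})$, of products of time translates of $\p_ta$ and $f$. Now
$$
\p_ta=\sum_\pm P_{\le8N}D_\pm z_\pm-\sum_\pm(\pm c)\,\p_xP_{\le8N}\big(a_\pm(x\mp ct)+z_\pm\big).
$$
The first sum is $O(N^2)$ in $L^\infty_{t,x}$, so it contributes $O(N^{-s})$ to $G_1$. The terms of the second sum are $O(N^{2-\si})$ in $L^{2,\infty}_\pm$, so they contribute $O(N^{-\si-s})$ to $G_2$.

\textbf{Second term.} We may replace $n$ by $n_{\le16K}$. By \eqref{W1} and the definition of $Y^s$, the contribution to $G_2$ is $O(N^{\si-s})$.

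\textbf{Third term.} The symbols of $Q_N$ and $1-\wq_N$ have supports at distance at least $N^2/8$. We may therefore replace $n$ by $(1-Q_{\le N/4})n_{\le16C_0N}$. By \eqref{W2}, and \eqref{X2} with $\nu=\frac12+j-s>0$, the contribution to $G_1$ is $O(N^{-s})$.

\textbf{Fourth term.} Only the frequencies $|\xi|\sim M$ of $n$ matter. If $M\ll N^2$, the same separation of supports shows that $V$ does not contribute. By \eqref{W1}, the contribution to $G_2$ is
$$
\lesssim\sum_{M>N}M^{-2\si-j}+\sum_{M\gtrsim N^2}M^{-2\si}\lesssim N^{\si-s}.
$$

\textbf{Fifth term.} By \eqref{III}, it contributes $O(N^{-s})$ to $G_1$.
\end{proof}

Lemmas \ref{le:nf} and \ref{le:core} suggest the following norm for forcing terms:
$$
\n{F}{Z^s}=\n{\cg F}{Y^s}+\sup_N\,\inf\big\{N^s\n{G_1}{2}+N^{s-\si}\n{G_2}{S'}:\ A_NF=\Pi_N(G_1+G_2)\big\}.
$$

We turn to the sound wave that $u$ generates. We localize in time with the weight
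$$
\eta(t)=\operatorname{sech}\gamma t,\qquad \theta=-\eta'/\eta=\gamma\tanh\gamma t,
$$
where $\gamma\in(0,1]$ will be small. For $0\le T\le1$, define $\cz_T(f,g)=z_++z_-$ by
$$
D_\pm z_\pm=\mp\tfrac12\,\mathbf 1_{[0,T]}(t)\,\eta^{-2}\,\p_x\operatorname{Re}(f\bar g),\qquad z_\pm|_{t=0}=0 .
$$
We apply this only to $f,g\in C(\R;H^\infty)$, for which it is a potential with $V=0$.

\begin{lemma}\label{le:wave}
If $j<\ka(\si)$, then
\begin{equation}\label{z1}
\n{\cz_T(f,g)}{W^j}\lesssim\n{f}{X^j}\n{g}{X^j}.
\end{equation}
If $0\le s_0<\min\{\frac12,\ka(\si)\}$, then
\begin{equation}\label{z2}
\Big\|\sup_t\Big|\int_0^tP_M(f\bar g)(t',y\pm ct')\,dt'\Big|\Big\|_{L^2_y}\lesssim M^{-2s_0-\si}\n{f}{X^{s_0}}\n{g}{X^{s_0}}.
\end{equation}
\end{lemma}

\begin{proof}
Normalize the norms to $1$. A product $f_K\bar g_{K'}$ contributes to $P_M(f\bar g)$ only if $\max\{K,K'\}\gtrsim M$. By symmetry, consider $K\ge K'$. If $g'$ is any partial sum of $g$, then
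\begin{align*}
\n{A_Kf\,\bar g'}{L^{2,1}_\pm}&\le\n{A_Kf}{S}\n{g'}{2}\lesssim K^{-j-\si},\\
\n{E_Kf\,\bar g'}{L^{2,1}_\pm}&\le\n{E_Kf}{2}\n{g'}{S}\lesssim K^{-1-\si}.
\end{align*}
So $\n{P_M(f\bar g)}{L^{2,1}_\pm}\lesssim M^{-j-\si}$, and integration along characteristics bounds $P_Mz_\pm$. By \eqref{X1}, we also have $\n{P_M(f\bar g)}{L^\infty_tL^1_x}\lesssim M^{-j}$. Bernstein's inequality then bounds $P_MD_\pm z_\pm$, which proves \eqref{z1}.

For \eqref{z2}, the terms with $K'>K/C_0$ satisfy
$$
\n{f_K\bar g_{K'}}{L^{2,1}_\pm}\le\n{f_K}{S}\n{g_{K'}}{2}\lesssim K^{-2s_0-\si}.
$$
The term $E_Kf\,\bar g_{\le K/C_0}$ is $O(K^{-1-\si})$, as above. There remains $F=P_M(A_Kf\,\bar g_{\le K/C_0})$ with $K\ge C_0$. On its Fourier support, $|\tau\pm c\xi|\sim K^2$. By the Cauchy--Schwarz inequality in the time frequency,
$$
\sup_t\Big|\int_0^tF(t',y\pm ct')\,dt'\Big|\lesssim K^{-1}\n{F(t,y\pm ct)}{L^2_t}
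$$
for each $y$. By \eqref{X2}, $K^{-1}\n{F}{2}\lesssim K^{-\frac12-2s_0}$. Summation over $K\gtrsim M$ gives \eqref{z2}.
\end{proof}

By integration by parts, \eqref{z2} remains true if the integrand is multiplied by a bounded function of $t'$ of bounded variation. The next estimate says that the generated wave, unlike the free one, is a perturbation.

\begin{corollary}\label{cor:cubic}
Let $\frac12-\si<j<\ka(\si)$ and $z=\cz_1(f,g)$. Then
\begin{align*}
\n{P_Mz_\pm}{L^{2,\infty}_\pm}&\lesssim M^\si\n{f}{X^j}\n{g}{X^j},\\
\n{zv}{Z^s}&\lesssim\n{f}{X^j}\n{g}{X^j}\n{v}{X^s}.
\end{align*}
\end{corollary}

\begin{proof}
The first bound follows from \eqref{z2} with $s_0=\frac12-\si$. For normalized $f,g,v$, it gives $\n{z_{\le8N}A_Nv}{S'}\lesssim N^{\si-s}$. So the large term in Lemma \ref{le:core} can be included in $G_2$. Now apply Lemmas \ref{le:nf} and \ref{le:core}, together with \eqref{z1}.
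\end{proof}

\subsection{The linear equation}
Let $n$ be a potential and $f\in H^\infty$. Let $U_nf$ be the solution of $\cl u=nu$ with $u(0)=f$. Its mass is conserved, and $|\frac d{dt}\n{\p_x^ru}{L^2}|\lesssim_n\n{u}{H^{r-1}}$ for integers $r\ge1$. Hence $u$, $u_t$ and $u_{tt}$ grow at most polynomially in every $H^r$. It follows that $v=\eta\,U_nf$ has finite $X^s$ norm. It solves
\begin{equation}\label{lin}
\cl v+i\theta v=nv+F
\end{equation}
with $F=0$.

\begin{proposition}\label{prop:lin}
For every sufficiently small $\gamma$, there is $\delta\in(0,\gamma]$ with the following property. Let $\n{n}{W^j}\le\delta$, and let $v\in X^s\cap C(\R;H^\infty)$ solve \eqref{lin}. If $s=0$, assume that $F=0$. Then
$$
\n{v}{X^s}\lesssim_\gamma\n{v(0)}{B^s}+\n{F}{Z^s}.
$$
\end{proposition}

\begin{proof}
Put $X=\n{v}{X^s}$ and $D=\delta X+\n{F}{Z^s}$. In this proof, the implicit constants do not depend on $\gamma$ or $\delta$.

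\textbf{Step 1: the elliptic region.} In \eqref{ell} we have $v=\ct(v,n)+\cg F-i\cg(\theta v)$. The gain $K^{-2}$ from $\cg$ shows that $\n{\cg(\theta v)}{Y^s}\lesssim\gamma\n{v}{*}$. By Lemma \ref{le:nf},
\begin{equation}\label{st1}
\n{v}{Y^s}\lesssim(\delta+\gamma)X+\n{\cg F}{Y^s}\lesssim D+\gamma X .
\end{equation}

\textbf{Step 2: local smoothing.} By Lemma \ref{le:core}, $w_N=A_Nv$ satisfies
\begin{equation}\label{wN}
\cl w_N+i\theta w_N=\Pi_N(n_{\le8N}w_N+G_1+G_2),
\end{equation}
with $\n{G_1}{2}\lesssim N^{-s}(D+\gamma^2X)$ and $\n{G_2}{S'}\lesssim N^{\si-s}D$. We have included in $G_1$ the term $-i[Q_N,\theta]\Pi_Nv$, which is $O(\gamma^2N^{-2}X)$. By \eqref{W1}, $\n{n_{\le8N}w_N}{2}\lesssim N^{1-2\si-s}D$. Lemma \ref{le:ls} and Bernstein's inequality now give
\begin{align}
N^{s+\si}\n{w_N}{S}&\lesssim N^s\n{w_N}{2}+D+\gamma X,\label{st2}\\
\n{\cl w_N}{2}&\lesssim N^{1-s}\big(N^{-2\si}+N^{\si-\frac12}\big)(D+\gamma X).\label{st2b}
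\end{align}

\textbf{Step 3: the initial value of $w_N$.} Let $q_N$ be the symbol of $Q_N$, which is even. Then $w_N-q_N(-\p_x^2)v=\Gamma v$, where $\Gamma$ has symbol
$$
\big(q_N(\tau)-q_N(\xi^2)\big)\mathbf 1_{|\xi|\le4N}.
$$
The operator $\Gamma$ annihilates $E_Kv$ unless $K\sim N$, and annihilates $w_K$ unless $K\gtrsim N$. On the support of $A_K$ with $K\gtrsim N$, its symbol is $O(K^{-2}|\tau+\xi^2|)$. Bernstein's inequality in $t$ gives $\n{\Gamma w_K}{L^\infty_tL^2_x}\lesssim K^{-1}\n{\cl w_K}{2}$. Summing, and using \eqref{st1} and \eqref{st2b}, we find
$$
N^s\n{w_N(0)}{L^2}\lesssim\n{v(0)}{B^s}+D+\gamma X .
$$

\textbf{Step 4: the energy estimate.} Since $n_{\le8N}$ is real and $\Pi_Nw_N=w_N$, equation \eqref{wN} gives
$$
\Big(\frac d{dt}+2\theta\Big)\n{w_N(t)}{L^2}^2=2\operatorname{Im}\int(G_1+G_2)\bar w_N\,dx .
$$
The right side has $L^1_t$ norm at most
$$
2\n{G_1}{2}\n{w_N}{2}+2\n{G_2}{S'}\n{w_N}{S}\lesssim N^{-2s}(DX+\gamma^2X^2).
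$$
For $t'$ between $0$ and $t$, we have $\eta(t)/\eta(t')\le2e^{-\gamma|t-t'|}$. Integrating, and using Step 3,
\begin{equation}\label{st4}
N^{2s}\n{w_N}{*}^2\lesssim\gamma^{-1}\big(\n{v(0)}{B^s}^2+D^2+DX\big)+\gamma X^2 .
\end{equation}

If $s>0$, we bound $\n{v}{*}$ by summing the blocks. If $s=0$, conservation of mass gives $\n{v}{*}^2\lesssim\gamma^{-1}\n{v(0)}{L^2}^2$. In both cases, \eqref{st1}, \eqref{st2} and \eqref{st4} show that $X^2$ is bounded by a constant times the right side of \eqref{st4}. Choosing first $\gamma$ and then $\delta$ small proves the claim.
\end{proof}

Each argument below uses finitely many choices of the parameters \eqref{par}. We fix $\gamma$ and $\delta$ small enough for all of them. The next lemma describes the dependence on the free wave.

\begin{lemma}\label{le:hol}
Let $\frac12-\si<s_0<\min\{s,\frac12\}$. There is $\alpha\in(0,1)$ with the following property. If $n=V+z$ and $n'=V'+z$ have $W^j$ norm at most $\delta$, and $f\in H^\infty$ has $\n{f}{B^s}\le1$, then
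$$
\n{\eta(U_nf-U_{n'}f)}{X^{s_0}}\lesssim\n{V-V'}{W^j}^\alpha .
$$
\end{lemma}

\begin{proof}
Let $\varepsilon=\n{V-V'}{W^j}$, $v'=\eta\,U_{n'}f$ and $e=\eta\,U_nf-v'$. By Proposition \ref{prop:lin}, both $v'$ and $e$ are bounded in $X^s$. The function $e$ solves \eqref{lin} with $F=(V-V')v'$ and $e(0)=0$. By \eqref{z2},
\begin{align*}
\n{e(t)}{L^2}^2&=2\operatorname{Im}\int_0^t\frac{\eta(t)^2}{\eta(t')^2}\int(V-V')v'\bar e\,dx\,dt'\\
&\lesssim\sum_M\varepsilon M^{1-\si}M^{-2s_0-\si}\lesssim\varepsilon .
\end{align*}
Since also $\n{e(t)}{L^2}\lesssim\eta(t)$, we obtain $\n{e}{*}\lesssim\varepsilon^{1/4}$. Therefore, for some $\alpha\in(0,\frac14]$,
$$
N^{s_0}\n{A_Ne}{*}+N^{s_0+\si}\n{A_Ne}{S}\lesssim\min\{N^2\varepsilon^{\frac14},N^{s_0-s}\}\lesssim\varepsilon^\alpha .
$$
Finally, Lemma \ref{le:nf} and the first inequality in \eqref{st1} bound $\n{e}{Y^{s_0}}$ by $C\gamma\n{e}{X^{s_0}}+O(\varepsilon)$, with $C$ independent of $\gamma$. The first term can be absorbed.
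\end{proof}

\subsection{Proof of Theorem \ref{th:ap}}
Let $(u,n_\pm)$ be a smooth solution of \eqref{Zc}, and let $V$ be the free wave with data $n_\pm(0)$. Define
\begin{equation}\label{ext}
z=\cz_1(\eta u,\eta u),\qquad v=\eta\,U_{V+z}u(0).
\end{equation}
On $[0,1]$ we have $n=V+z$ and $v=\eta u$. In particular, $z=\cz_1(v,v)$.

\begin{proposition}\label{prop:loc}
Let $j<\ka(\si)$. There is $\delta_0>0$ such that, if $\n{u(0)}{B^j}\le\delta_0$ and $\n{n_\pm(0)}{B^{\si-1}}\le\delta_0$, then
$$
\n{V}{W^j},\ \n{z}{W^j}\le\frac\delta2,\qquad \n{v}{X^j}\lesssim\n{u(0)}{B^j},\qquad \n{z}{W^j}\lesssim\n{u(0)}{B^j}^2 .
$$
\end{proposition}

\begin{proof}
Let $z^T=\cz_T(\eta u,\eta u)$ and $v^T=\eta\,U_{V+z^T}u(0)$, so that $z^T=\cz_T(v^T,v^T)$. Since $u$ is smooth, $\n{z^T}{W^j}$ is continuous in $T$, and it vanishes at $T=0$. As long as it is at most $\delta/2$, Proposition \ref{prop:lin} and \eqref{z1} give
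$$
\n{z^T}{W^j}\lesssim\n{v^T}{X^j}^2\lesssim\n{u(0)}{B^j}^2 .
$$
For small $\delta_0$, this bound is less than $\delta/4$. Hence it holds up to $T=1$.
\end{proof}

We now prove the theorem. By time reversal, it is enough to consider $t\ge0$. Choose $\si\in(0,l+1)$ so close to $l+1$ that $k<\ka(\si)$ and $\si-1+\min\{k,1\}>l+r$. Below, ``bounded'' means bounded in terms of $T$ and the norm of the data in $\ch^{k,l}$.

We first bound the sound wave, as in \cite{CHT}. Let $\mathcal M=1+\n{u_0}{L^2}^2$. Rescale with $\lambda$ so large that $\n{n_\pm(0)}{B^{\si-1}}\le\delta_0/2$ and $\lambda^{-2}\mathcal M\ll\delta_0^2$. By Proposition \ref{prop:loc} with $j=0$ and conservation of mass, a unit time step increases $\n{n_\pm}{B^{\si-1}}$ by at most $C\lambda^{-2}\mathcal M$. We can therefore take $\lfloor\delta_0\lambda^2/(2C\mathcal M)\rfloor$ steps. In the original variables, they cover a time $\gtrsim\mathcal M^{-1}$, which does not depend on $\lambda$. Repeating this finitely many times, with a new $\lambda$ each time, bounds $n_\pm$ in $B^{\si-1}$ on $[0,T]$.

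Next, let $j_i=\min\{i\si,k,1\}$ for $i=0,1,\dots$. Suppose that $u$ is bounded in $B^{j_i}$ on $[0,T]$, as is the case for $i=0$. After one rescaling, Proposition \ref{prop:loc} with $j=j_i$ applies at every starting time. Proposition \ref{prop:lin} with $s=j_{i+1}$, used on finitely many unit intervals, bounds $u$ in $B^{j_{i+1}}$. After finitely many steps we reach $j=\min\{k,1\}$.

Apply the same argument once more, with this $j$ and with some $s$ such that $k<s<\min\{\ka(\si),j+\si\}$. It shows that the propagator $U_n(t)$ of the equation $\cl u=nu$ satisfies
\begin{equation}\label{Un}
\sup_{0\le t\le T}\n{U_n(t)}{H^s\to B^s}\le C,\qquad \sup_{0\le t\le T}\n{U_n(t)}{H^k\to H^k}\le C .
\end{equation}
The second bound follows from the first by real interpolation with $L^2$, and it bounds $u$ in $H^k$. Finally, $n_\pm(t)-n_\pm(0,\cdot\mp t)$ is a finite sum of rescaled translates of the waves $z_\pm$ from the unit steps. Its $P_M$ piece is $O(M^{1-\si-j})$ in $L^2$, so it is bounded in $H^{l+r}$. \qed

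\subsection{Proof of Theorem \ref{th:wp}}
Fix a small $r>0$, and let $\si$ and $j=\min\{k,1\}$ be as in the preceding proof. Since $k>-\frac12-l$, we can take $\si$ so close to $l+1$ that there is $s_0$ with $\frac12-\si<s_0<\min\{j,\frac12\}$.

Consider two smooth solutions of \eqref{Zc} that satisfy the hypotheses of Proposition \ref{prop:loc}. Let $(V,z,v)$ and $(V',z',v')$ be given by \eqref{ext}, and put
$$
d(t)=\n{u(t)-u'(t)}{B^{s_0}}+\sum_\pm\n{n_\pm(t)-n'_\pm(t)}{B^{\si-1}} .
$$
Introduce the intermediate function $v''=\eta\,U_{V+z'}u'(0)$. By Lemma \ref{le:hol} with $s=j$,
$$
\n{v''-v'}{X^{s_0}}\lesssim d(0)^\alpha .
$$
The difference $v-v''$ solves \eqref{lin} with potential $V+z$ and forcing
$$
F=(z-z')v''=\cz_1(v+v',v-v')\,v'' .
$$
Apply Proposition \ref{prop:lin} and Corollary \ref{cor:cubic}, with both indices equal to $s_0$. This gives
$$
\n{v-v''}{X^{s_0}}\lesssim d(0)+\delta_0^2\n{v-v'}{X^{s_0}} .
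$$
For small $\delta_0$, we conclude that $\n{v-v'}{X^{s_0}}\lesssim d(0)^\alpha$. Together with \eqref{z1}, this yields
\begin{equation}\label{stab}
\sup_{0\le t\le1}d(t)\lesssim d(0)^\alpha .
\end{equation}

Now take a sequence of smooth data that is Cauchy in $\ch^{k,l}$, with solutions $(u^i,n^i_\pm)$. By Theorem \ref{th:ap}, one rescaling makes all of them small at all times in $[0,T]$. Finitely many applications of \eqref{stab} show that they are Cauchy in $C([0,T];L^2\times B^{\si-1}\times B^{\si-1})$.

We upgrade this convergence. The free waves converge in $H^l$, and the corrections are bounded in $H^{l+r}$. So $n^i_\pm$ is Cauchy in $C([0,T];H^l)$. Next, write
$$
u^i=U_{n^i}P_{\le M}u^i_0+U_{n^i}(1-P_{\le M})u^i_0 .
$$
By \eqref{Un}, the second term tends to zero in $H^k$ as $M\to\infty$, uniformly in $i$ and $t$. For fixed $M$, the first term is bounded in $B^s$ with $s>k$. Thus the high-frequency tails of $u^i$ are uniformly small in $H^k$, and $u^i$ is Cauchy in $C([0,T];H^k)$. The solution map sends Cauchy sequences to Cauchy sequences, so it has a unique continuous extension.

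It remains to pass to the limit in the product $nu$. On each rescaled unit interval, the potentials from \eqref{ext} satisfy $\n{(1-P_{\le M})(V^i+z^i)}{W^0}\to0$ as $M\to\infty$, uniformly in $i$, because $\si<l+1$ and $j>0$. By \eqref{JK}, $(n^i-P_{\le M}n^i)u^i\to0$ in distributions, uniformly in $i$. Letting first $i\to\infty$ and then $M\to\infty$ gives $\cl u=\lim_M(P_{\le M}n)u$. The other two equations pass to the limit directly. \qed

\section{Norm inflation -- preparations}\label{sec:4}
Let $k,l$ be as in Theorem \ref{th:ni}, and take $c=1$. The number $\si_*=l_*(k)+1$ satisfies
$$
0<\si_*<\tfrac12,\qquad \ka(\si_*)=k,\qquad k+\si_*\ge\tfrac65k>\tfrac12 .
$$
Choose $\rho\in(l+1,\si_*)$ so close to $\si_*$ that $\rho>0$ and $\ka(\rho)+\rho>\frac12$. We also require $k\le1+2\rho$ if $k\le\frac54$, and $\rho>\frac14$ if $k>\frac54$. Put
$$
\beta=\tfrac12\big(k-\ka(\rho)\big)>0,\qquad \mu=N^{-\beta}.
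$$
Then choose a positive $\si\in(l+1,\rho)$ close to $\rho$, and $s$, such that
$$
\max\{\ka(\rho)-\beta,\ \tfrac12-\si\}<s<\ka(\si).
$$
Let $f=e^{-x^2}$ and $u_{\rm fr}=e^{it\p_x^2}f$. We use data
\begin{equation}\label{data}
u(0)=\mu f,\qquad n_\pm(0)=a_\pm\in H^\infty,\qquad \n{a_\pm}{H^{\si-1}}\to0\ \text{ as }N\to\infty .
\end{equation}
These tend to zero in $\ch^{k,l}$. Let $V$ be the corresponding free wave, and $\tilde u=U_Vf$.

\begin{proposition}\label{prop:cmp}
For large $N$, uniformly for $0\le t\le1$,
$$
\n{u}{H^s}\lesssim\mu,\qquad \n{u-\mu\tilde u}{H^s}\lesssim\mu^3,\qquad \n{n-V}{H^{-1/2}}\lesssim\mu^2,\qquad \n{\tilde u-u_{\rm fr}}{L^2}\to0 .
$$
\end{proposition}

\begin{proof}
Choose $s<s'<\ka(\si)$ and $j=\min\{s',1\}$. Let $z,v$ be as in \eqref{ext}. Propositions \ref{prop:loc} and \ref{prop:lin} give $\n{v}{X^{s'}}\lesssim\mu$, which proves the first bound. Corollary \ref{cor:cubic} gives $\n{P_Mz}{L^\infty_tL^2_x}\lesssim\mu^2M^\si$, which proves the third. It also gives $\n{zv}{Z^{s'}}\lesssim\mu^3$. The function $v-\mu\eta\tilde u$ solves \eqref{lin} with potential $V$, forcing $zv$ and zero data. So the second bound follows from Proposition \ref{prop:lin}. The last statement is Lemma \ref{le:hol} with $V'=z=0$.
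\end{proof}

\section{Norm inflation -- proof of Theorem \ref{th:ni}}\label{sec:5}
We may assume $T\le\frac12$. We show that $\sup_{0\le t\le T}\n{u(t)}{H^k}\gtrsim N^\beta$ for a suitable choice of $a_\pm$ in \eqref{data}.

\subsection{The case $k\le\frac54$}
Here $\rho<\frac14$ and $\ka(\rho)=5\rho$. Take $a_\pm$ and $\Phi$ from Lemma \ref{le:drive}. Since $\int\chi^2f>0$, there is $t_0\in(0,T]$ such that
$$
c_0=\Big|\int_0^{t_0}\!\!\int u_{\rm fr}(t,x)\,\chi(x-t)\chi(x+t)\,dx\,dt\Big|>0 .
$$
The equation for $\tilde u$ gives
$$
i\frac d{dt}\langle\tilde u,\Phi\rangle=-\langle\tilde u,(\cl-V)\Phi\rangle .
$$
We have $\tilde u\to u_{\rm fr}$ strongly in $L^2([0,1]\times\R)$. Also, $\langle f,\Phi(0)\rangle=O(N^{-k})=o(N^{-5\rho})$ by Lemma \ref{le:drive}(2). Hence Lemma \ref{le:drive}(3) gives
$$
N^{5\rho}\,|\langle\tilde u(t_0),\Phi(t_0)\rangle|\to c_0 .
$$
By Proposition \ref{prop:cmp}, the nonlinear correction satisfies
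$$
|\langle u(t_0)-\mu\tilde u(t_0),\Phi(t_0)\rangle|\lesssim\mu^3N^{-s}\le\mu N^{-5\rho-\beta}.
$$
Using Lemma \ref{le:drive}(2) once more, we conclude that
$$
\n{u(t_0)}{H^k}\gtrsim N^k|\langle u(t_0),\Phi(t_0)\rangle|\gtrsim\mu N^{k-5\rho}=N^\beta .
$$

\subsection{The case $k>\frac54$}
Here $\ka(\rho)=1+\rho$ and $s>1$, and no trapping is needed. Take $a_+=N^{1-\rho}\chi(x)\cos Nx$ and $a_-=0$, which satisfy \eqref{data}. Choose $\zeta\in C_c^\infty((0,T)\times(-\frac12,\frac12))$ with $\iint u_{\rm fr}\bar\zeta=1$. Testing the equation against $\varphi=\zeta e^{iN(x-t)}$ gives
$$
\iint u\,\overline{\cl\varphi}=\iint Vu\bar\varphi+\iint(n-V)u\bar\varphi .
$$
By Proposition \ref{prop:cmp} and the Riemann--Lebesgue lemma, the first term on the right is $\frac12\mu N^{1-\rho}(1+o(1))$. Since $\n{u\bar\varphi}{H^{1/2}}\lesssim\mu N^{1/2}$, the second is $O(\mu^3N^{1/2})$, which is of lower order. The left side is at most $CN^{2-k}\sup_{0\le t\le T}\n{u(t)}{H^k}$. Therefore
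$$
\sup_{0\le t\le T}\n{u(t)}{H^k}\gtrsim\mu N^{k-1-\rho}=N^\beta .
$$
This proves Theorem \ref{th:ni}. \qed

\appendix
\section{Proof of Lemma \ref{le:ls}}
For $L\ge1$, let $\Omega_L$ be the part of the support of $A_N$ where $|\tau+\xi^2|\le L$. On any line $\tau\pm c\xi=\text{const}$, the values of $\xi$ that occur in $\Omega_L$ form a set of measure $O(L/N)$. Indeed, if $N$ is large and $L\ll N^2$, then $|\xi|\sim N$ on $\Omega_L$, and the derivative of $\xi^2\mp c\xi$ has size $N$. In the other cases, the trivial bound $8N$ suffices.

Suppose that $f$ has Fourier support in $\Omega_L$. Plancherel's theorem in $t$ and the Cauchy--Schwarz inequality in $\xi$ give
$$
\n{f}{S}\lesssim(L/N)^{\frac12}\n{f}{2}.
$$
By duality, $\n{\widehat F}{L^2(\Omega_L)}\lesssim(L/N)^{1/2}\n{F}{S'}$.

Let $L_0=N^{1-2\si}$. The part of $w$ with Fourier support in $\Omega_{L_0}$ has $S$ norm $O(N^{-\si}\n{w}{2})$. Split the rest into the $O(\log2N)$ pieces $\Omega_{2L}\setminus\Omega_L$, with $L=L_0,2L_0,\dots$. On each piece we divide the equation by $\tau+\xi^2$. The piece then has $S$ norm
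$$
\lesssim\Big(\frac LN\Big)^{\frac12}L^{-1}\Big(\n{F_1}{2}+\Big(\frac LN\Big)^{\frac12}\n{F_2}{S'}\Big).
$$
Since $(NL_0)^{-1/2}=N^{\si-1}$, summation over $L$ proves the lemma. \qed

\begin{thebibliography}{99}

\bibitem{BL} H. A. Biagioni and F. Linares, \emph{Ill-posedness for the Zakharov system with generalized nonlinearity}, Proc. Amer. Math. Soc. 131 (2003).

\bibitem{BC} J. Bourgain and J. Colliander, \emph{On wellposedness of the Zakharov system}, Int. Math. Res. Not. (1996).

\bibitem{CHN} T. Candy, S. Herr and K. Nakanishi, \emph{The Zakharov system in dimension $d\ge4$}, J. Eur. Math. Soc. 25 (2023).

\bibitem{CHOS} O. Christov, S. Hakkaev, S. Oh and A. G. Stefanov, \emph{Dynamics of the Drinfeld--Sokolov--Wilson system: well-posedness and (in)stability of the traveling waves}, arXiv:2502.14723.

\bibitem{CHT} J. Colliander, J. Holmer and N. Tzirakis, \emph{Low regularity global well-posedness for the Zakharov and Klein--Gordon--Schr\"odinger systems}, Trans. Amer. Math. Soc. 360 (2008).

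\bibitem{GTV} J. Ginibre, Y. Tsutsumi and G. Velo, \emph{On the Cauchy problem for the Zakharov system}, J. Funct. Anal. 151 (1997).

\bibitem{Gru} F. Grube, \emph{Norm inflation for the Zakharov system}, arXiv preprint (2022).

\bibitem{GN} Z. Guo and K. Nakanishi, \emph{Small energy scattering for the Zakharov system with radial symmetry}, Int. Math. Res. Not. (2014).

\bibitem{Hol} J. Holmer, \emph{Local ill-posedness of the 1D Zakharov system}, Electron. J. Differential Equations (2007), no. 24.

\bibitem{KPV} C. E. Kenig, G. Ponce and L. Vega, \emph{Oscillatory integrals and regularity of dispersive equations}, Indiana Univ. Math. J. 40 (1991).

\bibitem{KV} R. Killip and M. Vi\c{s}an, \emph{KdV is well-posed in $H^{-1}$}, Ann. of Math. 190 (2019).

\bibitem{MV} L. Molinet and S. Vento, \emph{Improvement of the energy method for strongly nonresonant dispersive equations and applications}, Anal. PDE 8 (2015).

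\bibitem{NW} J. von Neumann and E. Wigner, \emph{\"Uber merkw\"urdige diskrete Eigenwerte}, Phys. Z. 30 (1929).

\bibitem{San} A. Sanwal, \emph{Local well-posedness for the Zakharov system in dimension $d\le3$}, Discrete Contin. Dyn. Syst. 42 (2022).

\bibitem{Sha} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{SS} C. Sulem and P.-L. Sulem, \emph{Quelques r\'esultats de r\'egularit\'e pour les \'equations de la turbulence de Langmuir}, C. R. Acad. Sci. Paris 289 (1979).

\bibitem{Wang} J. Wang, \emph{Almost sharp global well-posedness and low-regularity blow-up for the two-dimensional periodic Zakharov system}, arXiv:2611.11048.

\bibitem{Zak} V. E. Zakharov, \emph{Collapse of Langmuir waves}, Sov. Phys. JETP 35 (1972).

\end{thebibliography}

\end{document}
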